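\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm,marginparwidth=1.75cm]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Md}{\mathcal{M}_d}

\title{Rigidity of complex SICs without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A SIC is a system of $d^2$ equiangular lines in $\mathbb{C}^d$.
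All known examples have Weyl--Heisenberg symmetry, and little is known about the set of all SICs once $d>3$.
Assuming no symmetry, we prove that in every dimension, the SICs modulo unitaries form a finite union of points and circles.
We then exclude the circles in $11/16$ of all dimensions, including $d=4$ and every $d\equiv1,2\bmod 4$.
In these dimensions there are only finitely many SICs, and all of them are algebraic.
\end{abstract}

\section{Introduction}

Fix an integer $d\geq2$, put $X:=\{1,\ldots,d^2\}$, and equip $\mathbb{C}^d$ with the inner product $(x,y)=x^*y$.
We write $\ii$ for the imaginary unit, $I$ for an identity matrix, $J$ for an all-ones matrix, and $\mathbf{1}$ for an all-ones vector.
For matrices, $\circ$ is the entrywise product, a bar is the entrywise conjugate, and $\|\cdot\|$ is the Frobenius norm.
This paper is about the following space.

\begin{definition}
A \textbf{SIC} is a tuple $\{x_i\}_{i\in X}$ of unit vectors in $\mathbb{C}^d$ with $|(x_i,x_j)|^2=\frac1{d+1}$ whenever $i\neq j$.
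\begin{itemize}
\item[(a)]
SICs $\{x_i\}$ and $\{x_i'\}$ are \textbf{congruent} if $x_i'=c_iUx_i$ for some unitary $U$ and unimodular scalars $c_i$.
\item[(b)]
The \textbf{moduli space} $\Md$ is the set of congruence classes.
Each class has exactly one Gram matrix $G=[(x_i,x_j)]$ with a positive first row, and we identify the class with this matrix.
\item[(c)]
A SIC is \textbf{isolated} if its class is an isolated point of $\Md$.
\end{itemize}
\end{definition}

Every SIC is a tight frame~\cite{RenesBKSC:04}.
Hence $\Md$ is the real algebraic set of Hermitian matrices $G$ that satisfy $G^2=dG$ and have the prescribed diagonal, first row, and off-diagonal moduli.
Allowing relabelings or antiunitaries would not affect any finiteness statement below.

Zauner conjectured that $\Md$ is never empty~\cite{Zauner:99}.
Radchenko and Wheeler recently announced a proof, building on~\cite{ApplebyFK:25,RadchenkoW:26,ApplebyFK:26}; see the account in~\cite{Varadarajan:26}.
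That work constructs orbits of the Weyl--Heisenberg group, and it leaves open what else $\Md$ contains.
Over finite fields, Iverson and Mixon~\cite{IversonM:25} found a large supply of other SICs, some with no symmetry at all, and they asked whether complex SICs can lack symmetry as well.

The space $\Md$ has been determined only for $d=2$, where it is finite, and for $d=3$, where it is one-dimensional~\cite{HughstonS:16,Szollosi:14}.
For $d>3$, a folklore conjecture predicts that there are finitely many Weyl--Heisenberg SICs (see~\cite{KoppL:24}), and Samuel and Gedik~\cite{SamuelG:24} explored $4\leq d\leq 7$ numerically without imposing symmetry.
The closest work to ours is by Bruzda, Goyeneche, and \.{Z}yczkowski~\cite{BruzdaGZ:17}.
They solved the linearized equations by computer to show that the known SICs with $4\leq d\leq16$ are isolated, and they asked whether SICs are isolated in every dimension $d>3$.
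Such a computation starts from an explicit SIC, so it says nothing about the unknown ones.
To our knowledge, $\Md$ has not been proved finite for any $d>3$.

We prove that $\Md$ has dimension at most one for every $d$, and that it is finite for a set of dimensions of density $11/16$.
This answers the question of Bruzda, Goyeneche, and \.{Z}yczkowski in those dimensions; the others remain open.
Section~2 states the main theorem and shows that a SIC can move only along circles like those in dimension~$3$.
Section~3 derives arithmetic obstructions to such circles.
Section~4 gives examples and returns to the question of asymmetric SICs.

\section{A rigidity theorem}

Here is the main theorem.

\begin{theorem}
\label{thm.main}
Let $d\geq2$.
\begin{itemize}
\item[(a)]
The space $\Md$ is a union of finitely many points and finitely many circles.
Each circle consists of the classes of a family of SICs $x_i(t)=(\cos t)x_i+(\sin t)\xi_i$ that satisfies
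\begin{equation}
\label{eq:circle}
\big(x_i(t),x_j(t)\big)=e^{2\ii tW_{ij}}(x_i,x_j),\qquad t\in\mathbb{R},
\end{equation}
where $W$ is a skew-symmetric $\{0,\pm1\}$-matrix with $d(d+1)/4$ entries of each sign in every row.
\item[(b)]
If $d=4$, or if $d\not\equiv0\bmod4$ and $d\not\equiv3,31\bmod32$, then there are no circles.
That is, $\Md$ is finite and every SIC in $\mathbb{C}^d$ is isolated.
\end{itemize}
\end{theorem}

This section proves part~(a).
As in~\cite{BruzdaGZ:17}, we begin by linearizing, but we do not show that the linearized equations have only trivial solutions.
Instead, we differentiate along a path of SICs three times.
The use of higher derivatives and the term ``flex'' are borrowed from the rigidity theory of frameworks~\cite{ConnellyW:96}.

We first set up some notation.
Given a SIC, put $P_i:=x_ix_i^*$ and $\kappa:=d/(d+1)$.
Let $F$ be the swap on $\mathbb{C}^d\otimes\mathbb{C}^d$, and let $E:=\frac12(I+F)$.
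It is standard~\cite{RenesBKSC:04} that the $P_i$ form a basis of $\mathbb{C}^{d\times d}$, that $\sum_iP_i=dI$, and that $\sum_iP_i\otimes P_i=2\kappa E$.
Thus, for all $M,M'\in\mathbb{C}^{d\times d}$,
\begin{equation}
\label{eq:design}
\sum_i\tr(P_iM)P_i=\kappa\big(M+(\tr M)I\big),
\qquad
\sum_i\tr(P_iM)\tr(P_iM')=\kappa(\tr MM'+\tr M\tr M').
\end{equation}
The \textit{symbol} of an operator $M$ on $\mathbb{C}^d\otimes\mathbb{C}^d$ is the $X\times X$ matrix with entries
\[
\sigma(M)_{ij}:=\tfrac{(d+1)^2}{d}\tr\big(M(P_i\otimes P_j)\big).
\]
The map $\sigma$ is injective, and it satisfies $\sigma(M^*)=\overline{\sigma(M)}$ and $\sigma(FMF)=\sigma(M)^\top$.
Equiangularity and~\eqref{eq:design} give, respectively,
\begin{gather}
\label{eq:symbol}
\sigma\Big(\sum_kM_k\otimes P_k\Big)_{ij}=(d+1)\tr\Big(P_i\Big(M_j+\frac1d\sum_kM_k\Big)\Big),\\
\label{eq:norm}
\|\sigma(M)\|=(d+1)\|M\|\quad\text{if $M$ is a sum of tensor products of traceless matrices.}
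\end{gather}

For vectors $a,b$, put $a\odot b:=E(a\otimes b)$.
For tuples $a=\{a_i\}_{i\in X}$ and $b=\{b_i\}_{i\in X}$, let $\Phi(a,b)$ be the matrix whose $i$th column is $a_i\odot b_i$, and abbreviate $\Phi:=\Phi(x,x)$.
Since $\Phi\Phi^*=2\kappa E$, the matrix $\Pi:=\frac1{2\kappa}\Phi^*\Phi$ is an orthogonal projection with $\Phi\Pi=\Phi$.
Any matrix $\Psi$ with columns indexed by $X$ satisfies $\|\Psi\Phi^*\|^2=2\kappa\|\Psi\Pi\|^2$, and so
\begin{equation}
\label{eq:bessel}
\|\Psi\Phi^*\|^2=2\kappa\|\Psi\|^2
\quad\Longrightarrow\quad
\Psi\Pi=\Psi.
\end{equation}

\begin{definition}
A \textbf{flex} of a SIC $x$ is a tuple $\xi=\{\xi_i\}_{i\in X}$ with $\xi_i\perp x_i$ and $\Phi(x,\xi)\Phi^*=0$.
A smooth family $x(t)$ of SICs, indexed by an open interval, is \textbf{horizontal} if $(x_i,\dot x_i)=0$ for every $i$ and $\sum_i\dot x_ix_i^*=0$.
\end{definition}

The flexes of a SIC form a \textit{complex} vector space.
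The linearized SIC equations are only real-linear, so part~(b) of the next lemma is stronger than one would expect.

\begin{lemma}
\label{lem:horizontal}
The following hold:
\begin{itemize}
\item[(a)] every smooth path in $\Md$ is locally represented by a horizontal family;
\item[(b)] the velocity $\dot x$ of a horizontal family is a flex of $x$ at all times.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the matrices $\frac1dG(t)$ are orthogonal projections of rank $d$.
Locally, their ranges have smoothly varying orthonormal bases, which give a smooth family of SICs with Gram matrices $G(t)$.
The matrix $\Sigma:=\sum_i\dot P_iP_i$ is traceless, and $\Sigma+\Sigma^*=\sum_i\dot P_i=0$.
Put $K:=-\Sigma/(d-\kappa)$, and let $U(t)$ be a unitary solution of $\dot U=UK$.
Since $\sum_iP_iKP_i=\kappa K$ by~\eqref{eq:design}, replacing $x_i$ with $Ux_i$ replaces $\Sigma$ with
\[
U\Big(\Sigma+\sum_i[K,P_i]P_i\Big)U^*=U\big(\Sigma+(d-\kappa)K\big)U^*=0.
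\]
Now multiply each $x_i$ by a smooth phase so that $(x_i,\dot x_i)=0$.
Then $\dot x_ix_i^*=\dot P_iP_i$, so the family is horizontal.

For (b), put $T:=\Phi(x,\dot x)\Phi^*$.
Differentiating $\Phi\Phi^*=2\kappa E$ gives $T+T^*=0$.
Therefore
\[
-\|T\|^2=\tr T^2=\sum_{i,j}(x_i,\dot x_j)(x_j,\dot x_i)|(x_i,x_j)|^2
=\frac1{d+1}\tr\Big[\Big(\sum_i\dot x_ix_i^*\Big)^2\Big]=0,
\]
where the third equality holds because the terms with $i=j$ vanish.
\end{proof}

To a flex $\xi$ we attach the $d\times d$ matrices $N_i:=\xi_ix_i^*$ and $\Lambda:=\frac1d\sum_i\xi_i\xi_i^*$, the $X\times X$ matrices
\[
A_{ij}:=\frac{(x_i,\xi_j)}{(x_i,x_j)},
\qquad
C_{ij}:=\frac{(\xi_i,\xi_j)}{(x_i,x_j)},
\qquad
L_{ij}:=\frac{(x_i,\Lambda x_j)}{(x_i,x_j)},
\]
and the operators
\[
R:=\sum_kN_k\otimes P_k,
\qquad
\rho:=\frac1{2\kappa}\sum_kN_k\otimes N_k,
\qquad
Q:=\sum_k\xi_k\xi_k^*\otimes P_k-\kappa\Lambda\otimes I.
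\]
Note that $N_i$ is traceless, that $A_{ij}=(d+1)\tr(P_iN_j)$, and that $C$, $L$, and $Q$ are Hermitian.

\begin{lemma}
\label{lem:flex}
Every flex $\xi$ satisfies the following:
\begin{itemize}
\item[(a)]
$\sum_iN_i=0$, $\ RF=R=-FRF$, $\ A^\top=-A$, and $A\mathbf{1}=0$;
\item[(b)]
$A^2=d\,A\circ A$ and $(A^*A)_{ij}=d(1+d\delta_{ij})C_{ij}$;
\item[(c)]
$L_{jj}=C_{jj}$ and $\sum_i|A_{ij}|^4=2d(d+1)C_{jj}^2$;
\item[(d)]
$QF=FQ$, $\ \sigma(Q)=A\circ\overline{A}$, and $\sigma(QF)=\overline{C}-L$, and this last matrix is real;
\item[(e)]
$R(x_i\otimes x_i)=\kappa(\xi_i\otimes x_i-x_i\otimes\xi_i)$;
\item[(f)]
$\sigma(2\kappa\rho)=-A\circ A$ and $\rho\Phi=\Phi(\xi,\xi)$, and $\Phi(\xi,\zeta)\Pi=\Phi(\xi,\zeta)$ for every flex $\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the identity $RF=R$ is immediate, and the definition of a flex says $R+FRF=0$.
Taking a partial trace gives $\sum_iN_i=0$, and so $A\mathbf{1}=0$.
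Then $\sigma(R)=A$ by~\eqref{eq:symbol}, whence $A+A^\top=0$.

For (b), equation~\eqref{eq:design} gives
\begin{align*}
(A^\top A)_{ij}&=d(d+1)\tr(N_iN_j)=d(d+1)(x_i,\xi_j)(x_j,\xi_i)=dA_{ij}A_{ji},\\
(A^*A)_{ij}&=d(d+1)\tr(N_i^*N_j)=d(d+1)(\xi_i,\xi_j)(x_j,x_i)=d(1+d\delta_{ij})C_{ij},
\end{align*}
and we apply $A^\top=-A$ to the first line.

For (c), we have $|A_{ij}|^2=(d+1)\tr(P_i\xi_j\xi_j^*)$.
Summing over $j$ gives $d(d+1)L_{ii}=(A^*A)_{ii}=d(d+1)C_{ii}$.
Squaring and summing over $i$ gives the second identity by~\eqref{eq:design}.

For (d), equation~\eqref{eq:symbol} gives $\sigma(Q)_{ij}=|A_{ij}|^2+(d+1)L_{ii}-(d+1)L_{ii}=|A_{ij}|^2$.
This symbol is symmetric, so $FQF=Q$.
Hence $QF$ is Hermitian and its symbol is real.
Since $QF=\sum_kN_k\otimes N_k^*-\kappa(\Lambda\otimes I)F$ and $AA^*=\overline{A^*A}$, we find
\[
\sigma(QF)_{ij}=\tfrac1d(AA^*)_{ij}-(d+1)(x_i,\Lambda x_j)(x_j,x_i)=(1+d\delta_{ij})\big(\overline{C_{ij}}-L_{ij}\big).
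\]
The diagonal entries vanish by (c), so the factor $1+d\delta_{ij}$ can be dropped.

For (e), let $\Psi$ have columns $\xi_i\otimes x_i-x_i\otimes\xi_i$.
Then $\Psi\Phi^*=R-FRF=2R$.
By~\eqref{eq:norm} and (b),
\[
\|\Psi\Phi^*\|^2=\frac{4\|A\|^2}{(d+1)^2}=4\kappa\sum_iC_{ii}=2\kappa\|\Psi\|^2.
\]
Now~\eqref{eq:bessel} gives $\Psi=\Psi\Pi=\kappa^{-1}R\Phi$.

For (f), the operator $\Phi(\xi,\xi)\Phi^*=2\kappa\rho$ has symbol $\frac1dAA^\top=-A\circ A$.
By~\eqref{eq:norm} and (c),
\[
\|\Phi(\xi,\xi)\Phi^*\|^2=\frac1{(d+1)^2}\sum_{i,j}|A_{ij}|^4=2\kappa\sum_jC_{jj}^2=2\kappa\|\Phi(\xi,\xi)\|^2.
\]
Now~\eqref{eq:bessel} gives $\Phi(\xi,\xi)=\Phi(\xi,\xi)\Pi=\rho\Phi$.
The last claim follows by applying this to the flexes $\xi$, $\zeta$, and $\xi+\zeta$.
\end{proof}

For the rest of the paper, $x(t)$ is a horizontal family, $\xi:=\dot x$, and the matrices above are those attached to $\xi$.
We write
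\[
A=\Omega+\ii W,
\]
with $\Omega$ and $W$ real and skew-symmetric.

\begin{lemma}
\label{lem:second}
The vectors $\zeta_i:=\ddot x_i+\Lambda x_i$ form a flex, and $\kappa\rho=-QE$.
Consequently, $\rho$ is Hermitian, $A\circ A$ is real, and
\begin{equation}
\label{eq:second}
A\circ A=A\circ\overline{A}+\overline{C}-L.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $(x_i,\xi_i)=0$ gives $(x_i,\ddot x_i)=-C_{ii}=-L_{ii}$, so $\zeta_i\perp x_i$.
Differentiating $\Phi(x,\xi)\Phi^*=0$ gives
\[
2\kappa\rho+\Phi(x,\ddot x)\Phi^*+2\Phi(x,\xi)\Phi(x,\xi)^*=0.
\]
Directly from the definitions,
\begin{equation}
\label{eq:mixed}
\Phi(x,\xi)\Phi(x,\xi)^*=E(Q+\kappa\Lambda\otimes I)E,
\qquad
\Phi(x,\Lambda x)\Phi^*=2\kappa E(\Lambda\otimes I)E.
\end{equation}
Since $Q$ commutes with $E$, it follows that
\[
T:=\Phi(x,\zeta)\Phi^*=-2\kappa\rho-2QE.
\]
We claim that $T=0$.
Since $T=ET$, the first expression for $T$ gives
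\[
\|T\|^2=\sum_i\big(\zeta_i\otimes x_i,\,T(x_i\otimes x_i)\big).
\]
We evaluate each term using the second expression.
By Lemma~\ref{lem:flex}(f), the vector $\rho(x_i\otimes x_i)=\xi_i\otimes\xi_i$ is orthogonal to $\zeta_i\otimes x_i$.
Also,
\[
\big(\zeta_i\otimes x_i,\,Q(x_i\otimes x_i)\big)
=\sum_k(\zeta_i,\xi_k)(\xi_k,x_i)|(x_i,x_k)|^2-\kappa(\zeta_i,\Lambda x_i)=0,
\]
because the term with $k=i$ vanishes, so that $|(x_i,x_k)|^2$ can be replaced with $\frac1{d+1}$ throughout.
This proves the claim.
Hence $\zeta$ is a flex and $2\kappa\rho=-Q-QF$.
The remaining statements follow from parts (d) and (f) of Lemma~\ref{lem:flex} by taking symbols.
\end{proof}

Next, we show that all $d^2$ vectors move at the same speed.

\begin{lemma}
\label{lem:scalar}
The matrix $\Lambda$ is a multiple of the identity, and $\Omega W=W\Omega=\Omega\circ W=0$.
\end{lemma}

\begin{proof}
Since $A^2=d\,A\circ A$ is real, we have $\Omega\circ W=0$ and $\Omega W=-W\Omega$.
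Hence
\[
A^*A=-\Omega^2-W^2-2\ii\,\Omega W.
\]
By parts (b) and (d) of Lemma~\ref{lem:flex},
\begin{equation}
\label{eq:D}
D:=L-L^\top=2\ii\operatorname{Im}L=-2\ii\operatorname{Im}C=\tfrac{4\ii}{d}\,\Omega W.
\end{equation}
The skew-symmetric matrices $A$ and $D$ therefore anticommute, so $A^\top D$ is skew-symmetric.
On the other hand, $D_{kj}=(d+1)\tr(P_k[\Lambda,P_j])$.
Equations~\eqref{eq:design} and~\eqref{eq:symbol} then give
\[
(A^\top D)_{ij}=d(d+1)\tr\big(N_i[\Lambda,P_j]\big)=d(d+1)\tr\big(P_j[N_i,\Lambda]\big)=d\,\sigma\big([R,\Lambda\otimes I]\big)_{ji}.
\]
Thus $M:=[R,\Lambda\otimes I]$ satisfies $M+FMF=0$.
Since $FRF=-R$, this says that $R$ commutes with $\Delta:=\Lambda\otimes I-I\otimes\Lambda$.
But $\Delta$ anticommutes with $F$, and so
\[
\Delta R=\Delta RF=R\Delta F=-RF\Delta=-R\Delta=-\Delta R.
\]
We conclude that $\Delta R=0$.
By Lemma~\ref{lem:flex}(e), applying this to $x_i\otimes x_i$ gives
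\[
(\Lambda\xi_i)\odot x_i=\xi_i\odot(\Lambda x_i).
\]
Projecting both tensor factors onto $x_i^\perp$, we obtain $\xi_i\odot\big((I-P_i)\Lambda x_i\big)=0$.
If $\xi_i\neq0$, then $x_i$ is an eigenvector of $\Lambda$.
If $\xi_i=0$, then $(x_i,\Lambda x_i)=C_{ii}=0$, and $\Lambda x_i=0$ since $\Lambda$ is positive semidefinite.
So the $x_i$ are pairwise nonorthogonal eigenvectors of the Hermitian matrix $\Lambda$, and they span $\mathbb{C}^d$.
It follows that $\Lambda$ is scalar.
Then $D=0$, and $\Omega W=0$ by~\eqref{eq:D}.
\end{proof}

By Lemma~\ref{lem:scalar}, a horizontal family with nonvanishing velocity can be reparameterized so that $\Lambda=I$.
One more derivative now determines the motion.

\begin{proposition}
\label{prop:circle}
Let $x(t)$ be a horizontal family with $\Lambda=I$, defined on an interval that contains~$0$.
Then $A$ is constant, $x_i(t)=(\cos t)x_i(0)+(\sin t)\xi_i(0)$, and
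\begin{equation}
\label{eq:third}
C=J-2\,W\circ W,
\qquad
\rho\,\Phi(x,\xi)=-\Phi(x,\xi).
\end{equation}
Furthermore, $W$ is as described in Theorem~\ref{thm.main}(a), and the formula for $x_i(t)$ defines SICs that satisfy~\eqref{eq:circle} for all real $t$.
\end{proposition}

\begin{proof}
We have $L=J$ and $\Omega\circ W=0$, so~\eqref{eq:second} gives the formula for $C$.
Differentiating $\rho\Phi=\Phi(\xi,\xi)$ and substituting $\dot\xi=\zeta-x$ gives
\[
\dot\rho\,\Phi+2\rho\,\Phi(x,\xi)=2\Phi(\xi,\zeta)-2\Phi(x,\xi).
\]
Multiply on the right by $I-\Pi$.
This annihilates $\Phi$, and it annihilates $\Phi(\xi,\zeta)$ by Lemmas~\ref{lem:flex}(f) and~\ref{lem:second}.
It fixes $\Phi(x,\xi)$ since $\xi$ is a flex.
This proves~\eqref{eq:third}.

Since $\rho$ is Hermitian, we deduce that
\[
\Phi(\xi,\xi)^*\Phi(x,\xi)=\Phi^*\rho\,\Phi(x,\xi)=-\Phi^*\Phi(x,\xi).
\]
The $(i,j)$ entry reads $(\xi_i,x_j)(\xi_i,\xi_j)=-(x_i,x_j)(x_i,\xi_j)$.
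Since $(\xi_i,x_j)=-\overline{A_{ij}}\,(x_i,x_j)$, this means $\overline{A_{ij}}\,C_{ij}=A_{ij}$.
Taking imaginary parts gives $W_{ij}^3=W_{ij}$.
Thus $W$ has entries in $\{0,\pm1\}$, and it is constant by continuity.
By Lemma~\ref{lem:flex}(b), the identity $A^*A\mathbf{1}=0$ says that $d^2+d-2\sum_jW_{ij}^2=0$.
Since also $W\mathbf{1}=0$, each row of $W$ has $d(d+1)/4$ entries of each sign.

Next,
\[
\frac{\mathrm{d}}{\mathrm{d}t}(x_i,x_j)=\big(A_{ij}-\overline{A_{ij}}\big)(x_i,x_j)=2\ii W_{ij}(x_i,x_j),
\]
which gives~\eqref{eq:circle} on our interval.
Put $Z_{ij}:=(x_i,\zeta_j)/(x_i,x_j)$.
The quotient rule gives
\[
\dot A_{ij}=C_{ij}+Z_{ij}-1-2\ii W_{ij}A_{ij}=Z_{ij}.
\]
Hence $Z=\dot\Omega$ is real and skew-symmetric.
Applying Lemma~\ref{lem:flex}(b) to the flex $\zeta$ shows that $Z^2$ has zero diagonal, so $Z=0$.
Therefore $A$ is constant and $\zeta=0$, that is, $\ddot x=-x$.
This gives the formula for $x_i(t)$.
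With that formula, both sides of~\eqref{eq:circle} are analytic on $\mathbb{R}$, so they agree everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(a)]
A real algebraic set is a finite union of connected smooth submanifolds~\cite[Proposition~2.9.10]{BochnakCR:98}.
Let $\mathcal{C}\subseteq\Md$ be one of these with positive dimension, and let $G\in\mathcal{C}$.
Every nonzero tangent vector $\dot G$ at $G$ is the velocity of a smooth path in $\mathcal{C}$.
By Lemma~\ref{lem:horizontal}(a) and Proposition~\ref{prop:circle}, this path locally traverses a family of the form~\eqref{eq:circle}.
After normalizing first rows, that family becomes the circle
\begin{equation}
\label{eq:coset}
\big\{\,[e^{2\ii tW'_{ij}}G_{ij}]:t\in\mathbb{R}\,\big\}\subseteq\Md,
\qquad
W'_{ij}:=W_{ij}+W_{1i}-W_{1j}.
\end{equation}
In particular, the nonzero matrix $[\dot G_{ij}/(\ii G_{ij})]$ spans the line $\mathbb{R}W'$.
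There are finitely many possibilities for $W'$, so the tangent space is a finite union of lines, and $\dim\mathcal{C}=1$.
Moreover, the line $\mathbb{R}W'$ varies continuously over the connected set $\mathcal{C}$, so it is constant.
Integrating shows that $\mathcal{C}$ lies in the single circle~\eqref{eq:coset}.
\end{proof}

\section{Circles and congruences}

The matrix $W$ in Theorem~\ref{thm.main}(a) is the signed adjacency matrix of a digraph on $X$ in which every in-degree and out-degree equals
\[
r:=\frac{d(d+1)}4.
\]
This already rules out circles in half of all dimensions.
To go further, we use the relationship between $W$ and $\Omega$.
Throughout this section, $x(t)$ is as in Proposition~\ref{prop:circle}, and
\[
S:=W\circ W,\qquad B:=J-I-S
\]
are the adjacency matrices of the underlying graph and its complement.
Then $S\mathbf{1}=2r\mathbf{1}$, $\Omega\mathbf{1}=0$, and $\Omega_{ij}=0$ whenever $B_{ij}=0$.

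\begin{lemma}
\label{lem:graph}
The following hold:
\begin{itemize}
\item[(a)] $\Omega_{ij}^2=-1-\frac2d(W^2)_{ij}$ whenever $B_{ij}=1$;
\item[(b)] $\Omega S=S\Omega=0$ and $\Omega(\Omega\circ\Omega)=-d\,\Omega$;
\item[(c)] for every $i$, the sums $\sum_j\Omega_{ij}^p$ for $p=1,2,3,4$ equal $0$, $2r$, $0$, $6r$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:scalar} and~\eqref{eq:third}, the two identities in Lemma~\ref{lem:flex}(b) become
\begin{equation}
\label{eq:two}
\Omega^2-W^2=d(\Omega\circ\Omega-S),
\qquad
-\Omega^2-W^2=d(J-2S+dI).
\end{equation}
Adding them gives (a).

By~\eqref{eq:design}, we have $N_j=\frac1d\sum_iA_{ij}P_i$, and so $\dot P_j=N_j+N_j^*=\frac2d\sum_i\Omega_{ij}P_i$.
The entries of $P_j(t)$ lie in the span of $1$, $\cos2t$, and $\sin2t$, so $\dddot P_j=-4\dot P_j$.
Since $\Omega$ is constant and the $P_i$ are linearly independent, it follows that $\Omega^3=-d^2\Omega$.
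Multiplying both equations in~\eqref{eq:two} by $\Omega$ and using $\Omega W=\Omega J=0$, we obtain $\Omega S=0$ and $\Omega(\Omega\circ\Omega)=-d\,\Omega$.
Transposing gives $S\Omega=0$, which completes (b).

In (c), the case $p=1$ is $\Omega\mathbf{1}=0$, and the case $p=3$ is the diagonal of the last identity in (b).
Lemma~\ref{lem:flex} gives $\sum_j|A_{ij}|^2=4r$ and $\sum_j|A_{ij}|^4=8r$.
The entries of $W$ contribute $2r$ to each of these sums, which settles $p=2$ and $p=4$.
\end{proof}

For odd $d$, we reduce modulo~$2$.
Let $\mathcal{O}\subseteq\overline{\mathbb{Q}}$ be the valuation ring of an extension of the $2$-adic valuation, and let $\mathfrak{m}$ be its maximal ideal.
Then $\mathcal{O}\cap\mathbb{Q}$ is the ring $\mathbb{Z}_{(2)}$ of fractions with odd denominator.
Congruences between matrices are taken entrywise modulo $\mathfrak{m}$.
Define
\[
Y:=\tfrac14(B+\Omega\circ\Omega),
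\qquad
\Gamma:=\tfrac12(B+\ii\,\Omega).
\]
If $d=4n-1$, then Lemma~\ref{lem:graph}(c) gives
\begin{equation}
\label{eq:rows}
\sum_jB_{ij}=2n(4n-3),
\qquad
\sum_jY_{ij}=2n(2n-1),
\qquad
\sum_jY_{ij}^2=n(3n-1).
\end{equation}

\begin{lemma}
\label{lem:parity}
If $d=4n-1$, then $Y$ has entries in $\mathbb{Z}_{(2)}$, $\Gamma$ has entries in $\mathcal{O}$, and $Y\equiv nB$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:graph}(a), the number $\Omega_{ij}^2$ is an odd element of $\mathbb{Z}_{(2)}$ whenever $B_{ij}=1$.
Hence $\Omega$ has entries in $\mathcal{O}$ and $\Omega\equiv B$.
It follows that
\[
0=\Omega S\equiv BS=2rJ-S-S^2,
\]
and so $W^2\equiv S^2\equiv S$.
Thus $(W^2)_{ij}$ is even whenever $B_{ij}=1$, and then $Y_{ij}=-(W^2)_{ij}/(2d)$ lies in $\mathbb{Z}_{(2)}$.
The other entries of $Y$ are zero.
Since $\Gamma\circ\Gamma-\Gamma+Y=0$, the entries of $\Gamma$ lie in $\mathcal{O}$.

By Lemma~\ref{lem:graph}(b), the matrix $S\Gamma=\frac12SB$ is rational.
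Its entries therefore lie in $\mathbb{Z}_{(2)}$, and each is congruent to its square.
Squaring is additive modulo $\mathfrak{m}$, so
\[
S\Gamma\equiv(S\Gamma)\circ(S\Gamma)\equiv S(\Gamma\circ\Gamma)=S\Gamma-SY.
\]
Hence $SY\equiv0$.
Next, Lemma~\ref{lem:graph}(b) gives $\Omega Y=\frac14(-\Omega-d\,\Omega)=-n\Omega$, so $BY\equiv nB$.
Finally, $Y$ is symmetric, so $JY\equiv0$ by~\eqref{eq:rows}.
Altogether, $Y=(J-S-B)Y\equiv nB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(b)]
Suppose $\Md$ contains a circle, so that there is a family as in Proposition~\ref{prop:circle}.
Then $r$ is an integer, so $d\equiv0$ or $3\bmod4$.
Three cases remain.

\medskip
\noindent
\textbf{Case I:} $d=4n-1$ with $n$ odd.
By Lemma~\ref{lem:parity}, $Y_{ij}^2\equiv B_{ij}\bmod8$ for all $i,j$.
Then~\eqref{eq:rows} gives $n(3n-1)\equiv2n(4n-3)\bmod8$.
Hence $n\equiv1\bmod8$, that is, $d\equiv3\bmod32$.

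\medskip
\noindent
\textbf{Case II:} $d=4n-1$ with $n$ even.
By Lemma~\ref{lem:parity}, $Y_{ij}(Y_{ij}-2)\equiv0\bmod8$ for all $i,j$.
Then~\eqref{eq:rows} gives $n(3-5n)\equiv0\bmod8$.
Hence $n\equiv0\bmod8$, that is, $d\equiv31\bmod32$.

\medskip
\noindent
\textbf{Case III:} $d=4$.
Each row of $B$ has five nonzero entries.
Fix a row, and let $s_0,\ldots,s_4$ be the corresponding entries of $\Omega$.
By Lemma~\ref{lem:graph}, their squares are rational and their first four power sums are $0,10,0,30$.
Newton's identities give
\[
\prod_m(s-s_m)=f(s)-c,
\qquad
f(s):=s^5-5s^3+5s,
\]
for some constant $c$.
Since $\sum_ms_m^2=10$, some $s_m$ equals $2\cos\theta$ with $\theta$ real.
We have $f(2\cos\theta)=2\cos5\theta$, so after reordering, $s_m=2\cos(\theta+2\pi m/5)$ for $m\in\mathbb{Z}/5\mathbb{Z}$.
The rational numbers $a_m:=s_m^2-2=2\cos(2\theta+4\pi m/5)$ then satisfy
\[
a_{m-1}+a_{m+1}=2\cos(4\pi/5)\,a_m.
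\]
Since $\cos(4\pi/5)$ is irrational, every $a_m$ vanishes.
This contradicts $\sum_ma_m^2=30-40+20=10$.
\end{proof}

It is known that whenever a SIC exists in $\mathbb{C}^d$, \textit{some} SIC has algebraic entries~\cite{GreavesIJM:22,VanLooO:26}.
In our dimensions, this holds for all of them up to congruence.

\begin{corollary}
\label{cor:algebraic}
For $d$ as in Theorem~\ref{thm.main}(b), there are at most $7^{2d^3}$ congruence classes of SICs in $\mathbb{C}^d$, and each contains a SIC with algebraic entries.
\end{corollary}

\begin{proof}
The SICs form a subset of $\mathbb{R}^{2d^3}$ defined by equations of degree at most~$4$.
By Milnor's bound~\cite{Milnor:64}, such a set has at most $4\cdot7^{2d^3-1}$ connected components.
Each component maps to a single point of the finite set $\Md$.
Next, $\Md$ is finite and defined over the real algebraic numbers, so its points have algebraic entries by the Tarski--Seidenberg principle.
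Applying Gram--Schmidt to a basis of SIC vectors then expresses the SIC in algebraic coordinates.
\end{proof}

The remaining odd dimensions can be handled under an integrality hypothesis.
The proof compares the rank of a matrix with its rank modulo~$2$, as is common in design theory.

\begin{theorem}
\label{thm:integral}
Let $d>3$ be odd, and let $G\in\Md$.
If the entries of $\sqrt{d+1}\,G$ are algebraic integers, then $G$ is an isolated point of $\Md$.
\end{theorem}

\begin{proof}
Suppose otherwise.
Then $G$ lies on a circle, so $d=4n-1$, and there is a family as in Proposition~\ref{prop:circle} with Gram matrix $G$ at $t=0$.
We work at $t=0$ and put $u_i:=(x_i+\ii\xi_i)/\sqrt2$.
Then
\[
(u_i,u_j)=\tfrac12G_{ij}\big(1+\ii A_{ij}+\ii\overline{A_{ij}}+C_{ij}\big)=G_{ij}(\delta_{ij}+2\Gamma_{ij}).
\]
By Lemma~\ref{lem:parity}, the matrix
\[
H:=\sqrt n\,[(u_i,u_j)]=\sqrt n\,I+\big(\sqrt{d+1}\,G\big)\circ\Gamma
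\]
has entries in $\mathcal{O}$.
Its rank is at most $d$.
Modulo $\mathfrak{m}$, the minors of $H\circ H$ are the squares of the minors of $H$, so $H\circ H$ has rank at most $d$ modulo $\mathfrak{m}$.

We now compute this rank in another way.
Put $E_-:=\frac12(E-\rho)$.
By~\eqref{eq:mixed} and Lemma~\ref{lem:second}, we have $\Phi(x,\xi)\Phi(x,\xi)^*=2\kappa E_-$.
Then~\eqref{eq:third} gives $\rho E_-=-E_-$, so $E_-$ is an orthogonal projection.
Since $\Phi(u,u)=E_-\Phi+\ii\,\Phi(x,\xi)$ and $\xi$ is a flex,
\[
\Phi(u,u)\Phi(u,u)^*=4\kappa E_-.
\]
Hence $\frac1dH\circ H=\frac1{4\kappa}\Phi(u,u)^*\Phi(u,u)$ is idempotent, and its rank equals its trace $dn$.
An idempotent over $\mathcal{O}$ keeps its rank modulo $\mathfrak{m}$: neither its rank nor that of its complement can increase, and the two still add up to $d^2$.
Therefore $dn\leq d$, which forces $d=3$.
\end{proof}

\section{Examples and discussion}

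We first check the theory against the one dimension in which circles are known to occur.

\begin{example}
Let $d=3$ and $\omega=e^{2\pi\ii/3}$, and index the standard basis $\{e_a\}$ by $\mathbb{Z}/3\mathbb{Z}$.
The well-known family
\[
x_{a,b}(t)=\tfrac1{\sqrt2}\big(e^{\ii t}e_a+\omega^be^{-\ii t}e_{a+1}\big),
\qquad a,b\in\mathbb{Z}/3\mathbb{Z},
\]
is horizontal with $\Lambda=I$.
The digraph of $W$ has an arc from $(a,b)$ to $(a+1,b')$ for all $a,b,b'$, so its out-degree is $r=3$.
The graph of $B$ consists of three triangles, and on these $\Omega_{ij}=\pm\sqrt3$.
The power sums of a row of $\Omega$ are $0,6,0,18$, and $Y=B$, in agreement with Lemmas~\ref{lem:graph} and~\ref{lem:parity}.
Up to congruence and relabeling, this family contains every SIC in $\mathbb{C}^3$~\cite{HughstonS:16,Szollosi:14}.
\end{example}

\begin{example}
Among the dimensions $4\leq d\leq30$, Theorem~\ref{thm.main}(b) covers all but $8$, $12$, $16$, $20$, $24$, and~$28$.
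In particular, $\Md$ is finite in each of the dimensions $4,5,6,7$ explored in~\cite{SamuelG:24}.
The smallest odd dimension greater than $3$ that is not covered is $31$.
\end{example}

\begin{example}
For a Weyl--Heisenberg SIC, the off-diagonal entries of $\sqrt{d+1}\,G$ are products of roots of unity and normalized overlaps of the fiducial vector.
Suppose these overlaps are algebraic units, as they are predicted to be in~\cite{ApplebyFK:25}.
If $d>3$ is odd, then Theorem~\ref{thm:integral} shows that the SIC is isolated among \textit{all} SICs.
\end{example}

These results bear on the problem of Iverson and Mixon~\cite{IversonM:25}.
A natural way to look for an asymmetric SIC is to deform a symmetric one and hope that the symmetry breaks.
In the dimensions of Theorem~\ref{thm.main}(b), this cannot work.
Any asymmetric SIC there is one of finitely many algebraic configurations by Corollary~\ref{cor:algebraic}, and so by~\cite{GreavesIJM:22} it reduces to a SIC over infinitely many finite fields.
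In the other dimensions, a deformation must follow circles, and each circle requires a digraph that satisfies Lemma~\ref{lem:graph}.

We have not been able to exclude these digraphs in general.
The power sums in Lemma~\ref{lem:graph}(c) cannot do so on their own: when $12$ divides $d$, they are attained by a row with $r/3$ entries equal to $\sqrt3$, another $r/3$ equal to $-\sqrt3$, and zeros elsewhere.
By Theorem~\ref{thm.main}, negative answers to both parts of the following problem would prove that $\Md$ is finite for every $d\neq3$.

\begin{problem}
Does $\Md$ contain a circle
\begin{itemize}
\item[(a)] for some $d>3$ with $d\equiv3$ or $31\bmod32$?
\item[(b)] for some $d\geq8$ with $d\equiv0\bmod4$?
\end{itemize}
\end{problem}

By Theorem~\ref{thm:integral}, a circle as in (a) would contain no point $G$ for which $\sqrt{d+1}\,G$ is integral.
The first case of (b) is $d=8$, where the computations in~\cite{BruzdaGZ:17} show that a circle would have to avoid Hoggar's lines.

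\end{document}
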